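\documentclass[a4paper,abstract,12pt]{scrartcl}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\pt}{\partial}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\ls}{\lesssim}
\renewcommand{\labelenumi}{\textup{(\roman{enumi})}}

\begin{document}
\title{\LARGE Instability of boson stars for the Einstein--Klein--Gordon system at the maximal mass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that a nodeless boson star is orbitally unstable whenever it is not a local minimizer of the mass at fixed charge, however degenerate the Hessian may be. We then show that the mass of linearly stable stars has a maximum, the Kaup limit, and that this maximum is attained by a nonlinearly unstable star.
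\end{abstract}

\section{Introduction}

This paper concerns the Einstein--Klein--Gordon system
\[
\mathrm{Ric}-\tfrac12Rg=2\Re(d\psi\otimes d\bar\psi)-(g^{\mu\nu}\pt_\mu\psi\,\pt_\nu\bar\psi+|\psi|^2)g,\qquad \Box_g\psi=\psi,
\]
for a complex scalar field $\psi$. It is the basic model of self-gravitating bosonic matter \cite{Kaup,RB}. We assume spherical symmetry and write
\[
g=-AZ^2dt^2+A^{-1}dr^2+r^2g_{S^2},\quad c=AZ,\quad u=(\psi,\Pi)=(\psi,\pt_t\psi/c),\quad Du=(\psi',\Pi),
\]
where $'=\pt_r$. For asymptotically flat solutions with a regular centre, the constraints can be integrated (cf.\ \cite{BCMN}), and the system reduces to
\begin{gather}
\pt_t\psi=c\Pi,\qquad \pt_t\Pi=r^{-2}(r^2c\psi')'-Z\psi,\label{EKG}\\
Z(r)=\exp\Big(-\int_r^\infty s|Du|^2\,ds\Big),\qquad
c(r)=\frac1r\int_0^rZ(1-s^2|\psi|^2)\,ds.\label{Zc}
\end{gather}

We use the real Hilbert spaces $H=H^1\times L^2$ and $X=H^2\times H^1$ of radial complex functions on $\R^3$, with the measure $r^2dr$. Integrals without limits are taken over $(0,\infty)$ with respect to $dr$, and a dot denotes the real inner product. A \emph{solution} is a function $u\in C(I,X)\cap C^1(I,H)$ satisfying \eqref{EKG} and $\inf_rc>0$. The ADM mass and the charge,
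\[
M(u)=\frac12\int(1-Z+r^2|\psi|^2Z),\qquad N(u)=\Im\int r^2\bar\psi\,\Pi,
\]
are conserved. With $\Omega(y,\tilde y)=\int r^2(y_1\cdot\tilde y_2-y_2\cdot\tilde y_1)$, equation \eqref{EKG} reads $\Omega(\pt_tu,\cdot)=M'(u)$, and $N'(u)=\Omega(iu,\cdot)$. Put $S_\omega=M-\omega N$.

By a \emph{boson star} we mean $u_*=(\phi,i\chi)\in X$ with $\phi>0$ and $\inf c>0$, such that $S_\omega'(u_*)=0$ for some $\omega>0$. This equation is
\begin{equation}\label{SP}
c\chi=\omega\phi,\qquad (r^2c\phi')'=r^2(Z-\omega^2/c)\phi,
\end{equation}
and it says that $e^{i\omega t}u_*$ solves \eqref{EKG}. We set
\begin{gather*}
H_+=\{y\in H\mid y_1,\ iy_2\text{ are real}\},\qquad H_-=iH_+,\\
L=S_\omega''(u_*),\qquad T=\{y\in H_+\mid\la N'(u_*),y\ra=0\},
\end{gather*}
and $d_H(u)=\inf_\theta\|u-e^{i\theta}u_*\|_H$. The distance $d_X$ is defined in the same way.

\begin{definition}
A boson star $u_*$ is \emph{linearly stable} if $\la Ly,y\ra\ge0$ on $T$. It is a \emph{local minimizer} if $M(u)\ge M(u_*)$ for all $u$ near $u_*$ in $X$ with $N(u)=N(u_*)$. It is \emph{unstable} if there is $\ve>0$ such that solutions with $u(0)$ arbitrarily close to $u_*$ in $X$ reach $d_H(u(t))\ge\ve$ at some $t>0$.
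\end{definition}

Linear stability is the usual criterion for the absence of growing radial modes. Note that a breakdown of the solution does not count as instability here.

Boson stars were found numerically by Kaup \cite{Kaup} and by Ruffini and Bonazzola \cite{RB}. Bizo\'n and Wasserman \cite{BW} proved that they exist. Computations show that the mass has a maximum along the family, about $0.633$, which is called the Kaup limit. According to the linear analyses of Gleiser and Watkins \cite{GW} and of Lee and Pang \cite{LP}, a growing mode appears beyond the maximum. Seidel and Suen \cite{SS} observed the resulting instability in simulations. At the maximum itself there is a zero mode but no growing mode, so linear theory does not decide stability. We know of no earlier proof of nonlinear instability for a boson star, either at the maximum or beyond it. For fluid stars, Had\v zi\'c and Lin \cite{HL} proved the linear turning point principle in general relativity. The nonlinear results of Hao and Miao \cite{HM} for the hard phase model, and the conditional ones of Lin and Wu \cite{LW} for Newtonian stars, concern stars with a growing mode.

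The Kaup limit is a degenerate case of the theory of Grillakis, Shatah and Strauss \cite{GSS}. Degenerate solitary waves of semilinear equations were studied by Comech and Pelinovsky \cite{CP}, Ohta \cite{Ohta}, Maeda \cite{Maeda} and Fukaya \cite{Fukaya}. These works need a simple zero mode and information on the degeneracy, such as a nonzero third derivative of the action. Neither is known for boson stars. Moreover, \eqref{EKG} is quasilinear, and the energy norm does not control the metric at the centre.

Our first result needs no assumption on the degeneracy.

\begin{theorem}\label{mt}
A boson star $u_*$ that is not a local minimizer is unstable. More precisely, there are $\ve_0,C>0$ with the following property. For each $\ve\in(0,\ve_0)$ there are solutions $u$ on intervals $[0,t_1]$, with the mass and charge of $u_*$ and with $\|u(0)-u_*\|_X$ arbitrarily small, such that
\[
\sup_{0\le t\le t_1}d_X(u(t))\le C\ve,\qquad d_H(u(t_1))\ge\ve/C.
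\]
\end{theorem}

In particular, every star that is not linearly stable is unstable. The second result treats the borderline.

\begin{theorem}\label{kaup}
\begin{enumerate}
\item The masses of the linearly stable boson stars have a maximum $M_*\in(0,\infty)$. It is attained by a linearly stable star that is unstable.
\item Every boson star of mass at least $M_*$ is unstable, except possibly a star of mass $M_*$ that lies on a nontrivial arc of stars with constant mass and charge.
\item Every boson star with sufficiently large $\phi(0)$ is unstable.
\end{enumerate}
\end{theorem}

\begin{remark}
No arc as in (ii) appears in the computed mass curve, but we do not exclude one. The proof of (ii) is local, so it applies to any star at which the mass has a local maximum among boson stars. We make no claim about the stability of local minimizers.
\end{remark}

The starting point is the idea of \cite{Fukaya}, which builds on \cite{Ohta,Maeda}. One follows the zero mode by a curve $\Psi$ on a level set of the charge, and controls the transversal directions by the conservation laws. The symplectic pairing of the solution with the zero mode then serves as a Lyapunov functional. We replace the curve by an exact analytic reduction and show that there are at most two zero modes. The explicit third derivative of \cite{Fukaya} is replaced by a Newton polygon argument, of the kind used for the converse of the Lagrange--Dirichlet theorem in two degrees of freedom \cite{Pal,Tal}. A normalization of the functional, modelled on the monotone quantity of Sundman and McGehee \cite{McG}, gives the speed of escape. Knowing this speed, we can keep the solution regular until it has escaped.

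Section \ref{sec:sc} gives a sufficient condition for instability and verifies it for stars that are not local minimizers. Sections \ref{sec:prf} and \ref{sec:kaup} prove the two theorems. The facts about the static equation needed for Theorem \ref{kaup} are proved in the appendices.

\section{Sufficient condition for instability}\label{sec:sc}

Fix a boson star $u_*$ and put $N_*=N(u_*)>0$. The form $\Omega$ vanishes on $H_+\times H_+$ and on $H_-\times H_-$. Since $M$ and $N$ are invariant under $(\psi,\Pi)\mapsto(\bar\psi,-\bar\Pi)$, the spaces $H_\pm$ are orthogonal for $L$ and for $N''$.

We have $\Omega(iu_*,u_*)=2N_*$. Hence, if $d_H(u)$ is small, the implicit function theorem gives a phase $\theta(u)$, smooth in $u\in H$, such that
\begin{equation}\label{gauge}
\tilde u=e^{-i\theta(u)}u,\qquad\Omega(u_*,\tilde u)=0,\qquad\|\tilde u-u_*\|_H\ls d_H(u).
\end{equation}
If $u\in X$, then also $\|\tilde u-u_*\|_X\ls d_X(u)$.

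The aim of this section is the following proposition. Part (iii) is the condition that yields instability.

\begin{proposition}\label{ud}
\begin{enumerate}
\item There are $d\ge0$ and $\nu_j\le0$, $q_j\in X\cap T$, $\pi_j\in X\cap H_-$ $(1\le j\le d)$ with
\begin{gather*}
\Omega(q_i,\pi_j)=\delta_{ij},\qquad\Omega(u_*,\pi_j)=0,\\
L\pi_j=\Omega(q_j,\cdot)\ \text{ on }H,\qquad Lq_j=\nu_j\Omega(\cdot,\pi_j)\ \text{ on }T.
\end{gather*}
Put $x(y)=(\Omega(y,\pi_j))_j\in\R^d$. For some $k_0>0$ and all $y\in H$,
\begin{align}
\la Ly,y\ra&\ge k_0\|y\|_H^2-C\big(|x(y)|^2+\la N'(u_*),y\ra^2+\Omega(u_*,y)^2\big),\label{co1}\\
\la Ly,y\ra&\ge\sum_j\Omega(q_j,y)^2-C\|y\|_H\big(|x(y)|+|\la N'(u_*),y\ra|\big).\label{co2}
\end{align}
If all $\nu_j$ vanish, then $d\le2$.

\item There are real-analytic maps $\Psi(x,n)\in X\cap H_+$ and $\varpi(x,n)>0$, defined near $(0,N_*)$ and equal to $u_*$ and $\omega$ there. They satisfy $x(\Psi)=x$, $N(\Psi)=n$ and
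\begin{equation}\label{LS}
S_\varpi'(\Psi)=\sum_j\pt_jV\,\Omega(\cdot,\pi_j),\qquad\text{where }V(x,n)=M(\Psi(x,n))-M(u_*).
\end{equation}
Moreover $\pt_nV=\varpi$. At $(0,N_*)$ we have $\pt_j\Psi=q_j$, $\pt_jV=0$ and $\pt_i\pt_jV=\nu_j\delta_{ij}$.

Let $u$ be near $u_*$ in $X$ with $\Omega(u_*,u)=0$. Put $x=x(u)$, $n=N(u)$ and $w=u-\Psi(x,n)$. Then
\begin{equation}\label{exp}
\begin{aligned}
M(u)-M(u_*)-V(x,n)&=\tfrac12\la Lw,w\ra+O\big((|x|+|n-N_*|+\|w\|_H)\|w\|_H^2\big)\\
&\ge\tfrac14k_0\|w\|_H^2.
\end{aligned}
\end{equation}

\item Suppose that $u_*$ is not a local minimizer, and write $V(x)=V(x,N_*)$. There are constants $\kappa,\lambda_1>0$, $k\ge2$ and $\delta,\eta\in(0,1)$, a relatively closed subset $\Sigma$ of $\{0<|x|<\lambda_1\}$, and a $C^1$ vector field $Y$ near $\Sigma$ with the following properties, where $\lambda=|x|$ and $\Phi=\kappa\lambda^k$.
\begin{enumerate}
\item Each sphere $|x|=\lambda<\lambda_1$ contains an interior point of $\Sigma$ at which $V=-\Phi+O(\lambda^\delta\Phi)$ and $|\nabla V|\ls\Phi/\lambda$.
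\item $V\ge-\Phi-C\lambda^\delta\Phi$ on $\Sigma$, and $V\ge-(1-\eta)\Phi$ on the relative boundary of $\Sigma$.
\item On $\Sigma$, the derivative $DY$ is bounded, $\xi\cdot DY\xi\ge(1-C\lambda^\delta)|\xi|^2$ for $\xi\in\R^d$, and
\[
Y=x+O(\lambda^{1+\delta}),\qquad Y\cdot\nabla V=kV+O(\lambda^\delta\Phi).
\]
\end{enumerate}
\end{enumerate}
\end{proposition}

We need two lemmas. With $c=c[u]$ and $Z=Z[u]$ given by \eqref{Zc}, define
\begin{gather*}
G(u)y=\big(cy_2,\ r^{-2}(r^2cy_1')'-Zy_1\big),\qquad F(u)=G(u)u,\\
(y,\tilde y)_u=\int r^2(c\,Dy\cdot D\tilde y+Zy_1\cdot\tilde y_1),\qquad
\zeta(y,\tilde y)(r)=\int_r^\infty s\,Dy\cdot D\tilde y\,ds.
\end{gather*}
Let $\mathcal B$ be the Banach algebra of bounded functions $f$ on $(0,\infty)$ with $\int|f'|^2\min(r,1)<\infty$.

\begin{lemma}\label{calc}
The maps $Z,c\colon X\to\mathcal B$, $F\colon X\to H$ and $M\colon X\to\R$ are real-analytic. We have $\la M'(u),y\ra=(u,y)_u=\Omega(F(u),y)$ and
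\begin{equation}\label{hess}
\la M''(u)y,y\ra=(y,y)_u-\int Z\big\{4r^2(\psi\cdot y_1)\zeta(u,y)+2(1-r^2|\psi|^2)\zeta(u,y)^2\big\}.
\end{equation}
The following hold uniformly on bounded subsets of $X$.
\begin{enumerate}
\item $\|Z[u]-Z[\hat u]\|_{\mathcal B}+\|c[u]-c[\hat u]\|_{\mathcal B}+\|G(u)-G(\hat u)\|_{X\to H}\ls\|u-\hat u\|_H$.
\item $M''(u)$ and $M'''(u)$ are bounded multilinear forms on $H$.
\item If $c[u]\ge c_0>0$, then $G(u)$ is skew-adjoint for $(\cdot,\cdot)_u$ with domain $X$, and
\begin{equation}\label{ell}
\|\hat u-u\|_X\ls\|F(\hat u)-F(u)\|_H+\|\hat u-u\|_H.
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
A radial $f\in H^1$ satisfies $|f|\ls\min(r^{-1/2},r^{-1})\|f\|_{H^1}$ and $\int|f|^2\ls\|f\|_{H^1}^2$. This applies to $y_1$ for $y\in H$, and to $|Du|$ for $u\in X$. Together with Fubini's theorem, it gives
\begin{align}
\|\zeta(u,y)\|_{\mathcal B}+\|r^2\psi\cdot y_1\|_{\mathcal B}&\ls\|u\|_X\|y\|_H,\label{b1}\\
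\|\zeta(y,\tilde y)\|_{L^1(dr)}+\|r^2y_1\cdot\tilde y_1\|_{L^1(dr)}&\ls\|y\|_H\|\tilde y\|_H.\label{b2}
\end{align}
The same pointwise bound shows that elements of $\mathcal B$ are multipliers on $H^1$, and that $G(u)\colon X\to H$ depends linearly and boundedly on $(c,Z)\in\mathcal B^2$. By Minkowski's inequality, the average $f\mapsto\int_0^1f(tr)\,dt$ is bounded on $\mathcal B$. Since $Z=e^{-\zeta(u,u)}$, the analyticity of $Z$, $c$, $F$ and statement (i) follow from \eqref{b1}. The formulas for $M'$ and $M''$ follow by differentiation, using $(rc)'=Z(1-r^2|\psi|^2)$. In particular $M$ is analytic.

Differentiate $Z(1-r^2|\psi|^2)$ two or three times in $u$. Each term is a bounded function times factors of the kind in \eqref{b1}, and at most one factor that is bilinear in the directions. We estimate one factor by \eqref{b2}, the bilinear one if it is present, and the others in $L^\infty$ by \eqref{b1}. This proves (ii).

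Finally, $Z'=r|Du|^2Z$ and $(r^2|\psi|^2)'$ are bounded, so $c$ is Lipschitz. Elliptic regularity gives the domain of $G(u)$ and the estimate $\|y\|_X\ls\|G(u)y\|_H+\|y\|_H$. Applying it to $y=\hat u-u$ and using (i), we obtain \eqref{ell}.
\end{proof}

\begin{lemma}\label{spec}
We have $\omega<1$, and $\phi$, $\phi'$ decay exponentially. The form $L$ is the sum of a coercive form and a compact form on $H$. On $H_-$ it is nonnegative with kernel $\R iu_*$. If $y\in H$ and $Ly=\Omega(f,\cdot)$ with $f\in H$, then $y\in X$.
\end{lemma}

\begin{proof}
By \eqref{SP} and $\phi>0$, for real test functions $f$ we have
\begin{equation}\label{gs}
\int r^2\big(cf'^2+(Z-\omega^2/c)f^2\big)=\int r^2c\phi^2\big((f/\phi)'\big)^2\ge0.
\end{equation}
Write $A=c/Z=1-2m/r$. Then \eqref{Zc} gives $m'=\frac12r^2(A|Du_*|^2+\phi^2)>0$ and $m(\infty)=M(u_*)$. Hence $cZ\le1-2m(1)/r$ for $r\ge1$. If $\omega\ge1$, then $Z-\omega^2/c\le-2m(1)Z/r$ there, and \eqref{gs} fails for $f(r)=f_0(r/R)$ with $R$ large. Thus $\omega<1$. Since $c,Z\to1$ at infinity, exponential decay follows from \eqref{SP}.

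Completing the square gives
\[
(y,y)_{u_*}-2\omega N(y)=\int r^2\big(c|y_1'|^2+c|y_2-i\omega y_1/c|^2+(Z-\omega^2/c)|y_1|^2\big).
\]
This is coercive up to a compact form, because $Z-\omega^2/c\to1-\omega^2>0$. If $y_n\rightharpoonup0$ in $H$, then $\zeta(u_*,y_n)\to0$ pointwise and boundedly, with uniformly small tails in $L^1(dr)$. Hence the integral in \eqref{hess} is a compact form. It vanishes on $H_-$, so the statement on $H_-$ follows from \eqref{gs}.

Lastly, $\la Ly,\tilde y\ra=(y,\tilde y)_{u_*}+\Omega\big((G'(u_*)y)u_*-i\omega y,\tilde y\big)$. By Lemma \ref{calc} (i), $(G'(u_*)y)u_*\in H$ for $y\in H$. Therefore $Ly=\Omega(f,\cdot)$ implies $G(u_*)y\in H$ in the sense of distributions, and so $y\in X$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{ud}]
(i) We use the separable structure of the linearized equation, as in \cite{LZ}. By Lemma \ref{spec}, $L$ is coercive on $\{\pi\in H_-\mid\Omega(u_*,\pi)=0\}$. For $q\in T$ we have $\Omega(q,iu_*)=0$. Hence there is a unique $Kq$ in that subspace with $LKq=\Omega(q,\cdot)$. The formula
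\[
(q,\tilde q)_*=\Omega(q,K\tilde q)=\la LKq,K\tilde q\ra
\]
defines a continuous, positive definite form on $T$.

For large $C_0$, the form $L+C_0(\cdot,\cdot)_*$ is coercive on $T$. Otherwise there would be unit vectors $y_n$ with $(y_n,y_n)_*\to0$ and $\limsup\la Ly_n,y_n\ra\le0$. They would converge weakly to zero, contrary to Lemma \ref{spec}.

With respect to this inner product, $L$ is represented by a positive definite operator plus a compact one. Its nonpositive spectral subspace is therefore finite-dimensional. It has a $(\cdot,\cdot)_*$-orthonormal basis $q_1,\dots,q_d$ with $Lq_j=\nu_j(q_j,\cdot)_*$ on $T$ and $\nu_j\le0$. On the $(\cdot,\cdot)_*$-orthogonal complement, $L$ is coercive.

Put $\pi_j=Kq_j$. This gives the stated identities and \eqref{co1}. The $\pi_j$ are orthonormal for $L$, so Bessel's inequality on $H_-$ gives \eqref{co2}. On $H$ we have $Lq_j=\nu_j\Omega(\cdot,\pi_j)+\mu_jN'(u_*)$ for some $\mu_j\in\R$. Lemma \ref{spec} now shows that $q_j,\pi_j\in X$.

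Suppose that all $\nu_j$ vanish, and let $q=(f,ig)$ be in the span of the $q_j$. Then $Lq=\mu N'(u_*)$ for some $\mu$. Let $\hat z$ and $\hat c$ be the derivatives of $\log Z$ and $c$ at $u_*$ in the direction $q$, diminished by $\mu/\omega$ and $\mu c/\omega$ respectively. Linearizing \eqref{Zc} and \eqref{SP}, we find
\begin{align*}
cg+\chi\hat c&=\omega f,&\big(r^2(cf'+\hat c\phi')\big)'&=r^2(Zf+Z\hat z\phi-\omega g),\\
\hat z'&=2r(\phi'f'+\chi g),&(r\hat c)'&=Z(1-r^2\phi^2)\hat z-2r^2Z\phi f.
\end{align*}
Let $\sigma(r)=\sup_{[0,r]}(|f|+|\hat z|)$. Since $\phi'=O(r)$, on bounded intervals we get $|\hat c|+|g|\ls\sigma$ and $|f'|+|\hat z'|\ls r\sigma$. By Gronwall's inequality, $f(0)=\hat z(0)=0$ implies $q=0$. Hence $d\le2$.

(ii) We solve
\[
F(\Psi)-i\varpi\Psi+\sum_ja_j\pi_j=0,\qquad N(\Psi)=n,\qquad x(\Psi)=x
\]
for $(\Psi,\varpi,a)\in(X\cap H_+)\times\R\times\R^d$. The first equation takes values in $H_-$. The linearization at $(u_*,\omega,0)$ is an isomorphism, by \eqref{co1}, the Lax--Milgram theorem and the last assertion of Lemma \ref{spec}. So the analytic implicit function theorem applies.

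The first equation says $S_\varpi'(\Psi)=\sum_ja_j\Omega(\cdot,\pi_j)$. Pairing it with $\pt_j\Psi$ and $\pt_n\Psi$ gives $a_j=\pt_jV$ and $\varpi=\pt_nV$. The linearized problem in the direction $x_j$ is solved by $\pt_j\Psi=q_j$ and $\pt_ja_i=\nu_j\delta_{ij}$.

The remainder $w$ satisfies
\begin{equation}\label{orth}
x(w)=0,\qquad\Omega(u_*,w)=0,\qquad\la N'(\Psi),w\ra=-N(w).
\end{equation}
Thus $\la S_\varpi'(\Psi),w\ra=0$ by \eqref{LS}. Since $M(u)-M(\Psi)=S_\varpi(u)-S_\varpi(\Psi)$, Taylor's formula, Lemma \ref{calc} (ii) and \eqref{co1} give \eqref{exp}.

(iii) By \eqref{gauge} and \eqref{exp}, $V$ takes negative values arbitrarily near $0$. Let $V_l$, with $l\ge2$, be its lowest nonzero homogeneous part.

Suppose first that $V_l$ takes a negative value. We then choose $k=l$, $\kappa=-\min_{|x|=1}V_l$ and $Y=x$, and let $\Sigma$ be the whole punctured ball. The points in (a) are taken on a ray through a minimum point of $V_l$ on the unit sphere. This case includes $d=1$ and the case where some $\nu_j$ is negative.

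By (i), it remains to treat $d=2$ with $V_l\ge0$. Use polar coordinates $(\lambda,\vartheta)$. The function $\pt_\vartheta V$ is not identically zero, since $V$ changes sign on small circles. By the theorems of Weierstrass and Puiseux, its zeros for small $\lambda>0$ lie on finitely many curves. Each is given by a convergent power series in $\lambda^{1/n}$, for some integer $n$. The difference of two such series has a constant sign for small $\lambda$. Hence one of these curves, $\vartheta=\vartheta_0(\lambda)$, minimizes $V$ on every small circle. Along it, $V=-\kappa\lambda^k(1+O(\lambda^{1/n}))$ with $\kappa>0$ and $k>l$. The gradient is radial on this curve, so (a) holds there.

Expand
\[
V(\lambda,\vartheta_0(\lambda)+\tau)=\sum_{i,j}v_{ij}\lambda^i\tau^j,\qquad i\in n^{-1}\mathbb N,\quad j=0,1,\dots,
\]
and put $\beta=\max\{(k-i)/j\mid j\ge1,\ v_{ij}\ne0\}$. Since $V_l\ne0$ and $l<k$, we have $\beta>0$. For $|\xi|\le2$ we obtain
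\[
V(\lambda,\vartheta_0(\lambda)+\lambda^\beta\xi)=\lambda^k\big(f(\xi)+\mathcal R(\lambda,\xi)\big),\qquad|\mathcal R|+|\lambda\pt_\lambda\mathcal R|\ls\lambda^\delta,
\]
with some $0<\delta<\min(\beta,1/n)$. Here $f$ is a nonconstant polynomial, and $f\ge f(0)=-\kappa$ on $[-2,2]$. Choose $\xi_1\in(0,1]$ with $f(\pm\xi_1)>-\kappa$. Then (b) holds for
\[
\Sigma=\{|\vartheta-\vartheta_0(\lambda)|\le\xi_1\lambda^\beta\}.
\]
Let $Y$ be $\lambda\pt_\lambda$ at fixed $\xi$. Thus $Y=x+hx^\perp$ with $h=\lambda\vartheta_0'(\lambda)+\beta(\vartheta-\vartheta_0(\lambda))$. Then $Y\cdot\nabla V=kV+O(\lambda^{k+\delta})$. On $\Sigma$ we also have $|h|+|\lambda\pt_\lambda h|\ls\lambda^\delta$ and $\pt_\vartheta h=\beta$. Hence $DY=I+\beta e_\vartheta\otimes e_\vartheta+O(\lambda^\delta)$, which proves (c).
\end{proof}

\section{Proof of Theorem \ref{mt}}\label{sec:prf}

In this section $u_*$ is not a local minimizer. We omit the argument $n=N_*$ of $\Psi$, $\varpi$ and $V$.

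\begin{lemma}\label{lwp}
There are $\ve_1,t_0>0$ such that every $u_0$ with $d_X(u_0)\le\ve_1$ is the initial value of a unique solution on $[0,t_0]$. It conserves $M$ and $N$.
\end{lemma}

\begin{proof}
This is the scheme of \cite{HKM}. Consider curves $\hat u$ with $\hat u(0)=u_0$, bounded by $K$ in $X$ and $K'$-Lipschitz in $H$. By Lemma \ref{calc}, for small $t_0$ the operators $G(\hat u(t))$ have the following properties. They are skew-adjoint for equivalent inner products that are Lipschitz in $t$. They have the common domain $X$, and they are Lipschitz in $t$ as operators $X\to H$.

For such families, Kato's linear theorem \cite{Kato} gives a unique solution $y\in C([0,t_0],X)\cap C^1([0,t_0],H)$ of $\pt_ty=G(\hat u)y$ with $y(0)=u_0$. The quantity $\|(1-G(\hat u))y\|_{\hat u}$ grows at most by a factor $e^{C(K,K')t}$. For large $K,K'$ and then small $t_0$, the map $\hat u\mapsto y$ thus preserves our set of curves. By Lemma \ref{calc} (i) it is a contraction in $C([0,t_0],H)$.

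Conservation follows from $\la M'(u),F(u)\ra=0$ and $\la N'(u),F(u)\ra=-\la M'(u),iu\ra=0$.
\end{proof}

We decrease $\ve_1$ when necessary. In the next two lemmas, $u$ is a solution with $N(u)=N_*$ and $d_X(u(t))\le\ve_1$. With $\tilde u$ and $\theta$ from \eqref{gauge}, put
\[
x=x(\tilde u),\qquad w=\tilde u-\Psi(x),\qquad p_j=\Omega(\pt_j\Psi(x),\tilde u)=\Omega(\pt_j\Psi(x),w),\qquad v=\pt_t\tilde u.
\]
Then
\begin{equation}\label{v}
v=F(\tilde u)-i\dot\theta\tilde u,\qquad\Omega(v,\cdot)=S_{\dot\theta}'(\tilde u),\qquad\Omega(u_*,v)=\la N'(\tilde u),v\ra=0.
\end{equation}

\begin{lemma}\label{mod}
We have $|\dot\theta-\varpi(x)|\ls\|w\|_H$ and
\begin{gather}
\dot x=p+O\big((|x|+\|w\|_H)\|w\|_H\big),\qquad\dot p=-\nabla V(x)+O(\|w\|_H^2),\label{ode}\\
\tfrac12|p|^2+V(x)\le M(u)-M(u_*)+C(|x|+\|w\|_H)\|w\|_H^2.\label{en}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{v}, \eqref{LS} and Lemma \ref{calc} (ii), we have in $H^*$
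\begin{equation}\label{tay}
\Omega(v,\cdot)=\sum_i\pt_iV\,\Omega(\cdot,\pi_i)+S_\varpi''(\Psi)w-(\dot\theta-\varpi)N'(\tilde u)+O(\|w\|_H^2).
\end{equation}
Testing with $u_*$ and using $\Omega(u_*,\pi_i)=0$ gives the bound on $\dot\theta-\varpi$.

Next test with $\pi_j$. We have $\Omega(\pi_j,\pi_i)=0$ and $\la N'(\Psi),\pi_j\ra=0$, and
\[
\la Lw,\pi_j\ra=\Omega(q_j,w)=p_j+O(|x|\|w\|_H).
\]
This gives the equation for $\dot x$.

Differentiating \eqref{LS}, we get
\[
S_\varpi''(\Psi)\pt_j\Psi=\pt_j\varpi\,N'(\Psi)+\sum_i\pt_i\pt_jV\,\Omega(\cdot,\pi_i).
\]
By \eqref{orth}, its pairing with $w$ is $O(\|w\|_H^2)$. Moreover $\la N'(\Psi),\pt_j\Psi\ra=0$ and $\Omega(\pt_j\Psi,\pi_i)=\delta_{ij}$. Thus \eqref{tay} gives $\Omega(v,\pt_j\Psi)=\pt_jV+O(\|w\|_H^2)$. Since
\[
\dot p_j=\sum_i\dot x_i\,\Omega(\pt_i\pt_j\Psi,w)-\Omega(v,\pt_j\Psi),
\]
the equation for $\dot p$ follows. Finally, \eqref{en} follows from \eqref{exp}, \eqref{co2} and \eqref{orth}.
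\end{proof}

\begin{lemma}\label{high}
We have
\begin{gather}
\|v(t)\|_H^2\ls\|v(0)\|_H^2+\|w(t)\|_H^2+\int_0^t\|v\|_H^3\,ds,\label{h1}\\
\|\tilde u-u_*\|_X\ls\|v\|_H+|x|+\|w\|_H.\label{h2}
\end{gather}
\end{lemma}

\begin{proof}
By \eqref{v}, $\dot\theta=\la M'(\tilde u),u_*\ra/\la N'(\tilde u),u_*\ra$. Hence $|\ddot\theta|\ls\|v\|_H$. Let $v_h$ and $\omega_h$ be the forward difference quotients of $\tilde u$ and $\dot\theta$ with step $h$, and put
\[
L_h(t)=\int_0^1M''(\tilde u(t)+shv_h(t))\,ds-\dot\theta(t)N''.
\]
Then $v_h$ is $C^1$ in $H$, and $\Omega(\pt_tv_h,\cdot)=L_hv_h-\omega_hN'(\tilde u(t+h))$. Testing with $\pt_tv_h$ and using $\la N'(\tilde u),v\ra=0$, we find
\[
\la L_hv_h,\pt_tv_h\ra=-\omega_h\la N''v_h,v(t)\ra.
\]
By Lemma \ref{calc} (ii), $L_h$ is Lipschitz in $t$ as a form on $H$, with $\|\pt_tL_h\|\ls\|v(t)\|_H+\|v(t+h)\|_H$. We integrate the derivative of $\la L_hv_h,v_h\ra$ and let $h\to0$. For $Q=\la S_{\dot\theta}''(\tilde u)v,v\ra$, this gives
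\[
|Q(t)-Q(0)|\ls\int_0^t\|v\|_H^3\,ds.
\]
Now $|x(v)|=|\dot x|\ls\|w\|_H$. Therefore \eqref{co1} and \eqref{v} give $Q\ge\frac12k_0\|v\|_H^2-C\|w\|_H^2$ for small $\ve_1$. This proves \eqref{h1}.

Estimate \eqref{h2} follows from \eqref{ell}, because $F(\tilde u)-F(u_*)=v+i\dot\theta\tilde u-i\omega u_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mt}]
Let $0<\lambda_0<\ve$ be small, and let $x_0$ be the point of Proposition \ref{ud} (iii)(a) with $|x_0|=\lambda_0$. Put $\pi=\lambda_0^{-1}\sum_jx_{0,j}\pi_j$ and
\[
u_0=\Psi\big(x_0,N_*-s^2N(\pi)\big)+s\pi.
\]
Then $N(u_0)=N_*$, $\Omega(u_*,u_0)=0$ and $x(u_0)=x_0$. By \eqref{exp},
\[
M(u_0)-M(u_*)=V(x_0)+\tfrac12s^2\big(1+O(\lambda_0+s)\big).
\]
So we can choose $s=\sqrt{2\Phi(\lambda_0)}\,(1+O(\lambda_0^\delta))$ with $M(u_0)=M(u_*)$. Since $k\ge2$, we have $\sqrt\Phi\ls\lambda$, and hence $\|u_0-u_*\|_X\ls\lambda_0$.

Let $u$ be the solution with initial value $u_0$, and let $\lambda=|x(t)|$. We define the Lyapunov functional and its normalization by
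\[
\mathcal A=p\cdot Y(x),\qquad\sigma=\frac{\mathcal A}{\lambda\sqrt{2\Phi}}.
\]
Initially $\sigma=1+O(\lambda_0^\delta)$ and $\|w\|_X\ls s$. By \eqref{LS}, $F(\Psi)-i\varpi\Psi=-\sum_j\pt_jV\,\pi_j$. Hence (a) and Lemma \ref{mod} give
\[
\|v(0)\|_H\ls|\nabla V(x_0)|+s\ls\sqrt{\Phi(\lambda_0)}.
\]
Let $K$ be a large constant, to be fixed before $\ve$. Consider the largest time interval starting at $0$ on which $u$ exists and
\begin{equation}\label{boot}
\lambda\le\ve,\qquad x\in\Sigma,\qquad\sigma\ge\tfrac12,\qquad\|v\|_H^2\le K\Phi,\qquad d_X(u)\le\ve_1.
\end{equation}
We show that the last four conditions improve. The constants below do not depend on $K$, $\ve$ or $\lambda_0$.

By \eqref{exp} and (b), $|p|^2\ls\|w\|_H^2\ls-V\ls\Phi$. Thus Lemma \ref{mod} becomes
\begin{equation}\label{red}
\dot x=p+O(\lambda\sqrt\Phi),\qquad\dot p=-\nabla V+O(\Phi),\qquad\tfrac12|p|^2\le-V+C\lambda\Phi.
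\end{equation}
Using (c), we obtain
\begin{gather*}
\dot{\mathcal A}=p\cdot DY\dot x+\dot p\cdot Y\ge|p|^2-kV-C\lambda^\delta\Phi\ge\big(1+\tfrac k2\big)|p|^2-C\lambda^\delta\Phi,\\
\dot\lambda=\sqrt{2\Phi}\,\big(\sigma+O(\lambda^\delta)\big),\qquad\mathcal A\dot\lambda/\lambda\le|p|^2+C\lambda^\delta\Phi.
\end{gather*}
In particular $\dot\lambda\ge\frac12\sqrt\Phi$. The terms $|p|^2$ cancel in the derivative of $\sigma$:
\[
\dot\sigma=\frac{\dot{\mathcal A}-(1+k/2)\mathcal A\dot\lambda/\lambda}{\lambda\sqrt{2\Phi}}\ge-C\lambda^{\delta-1}\sqrt\Phi\ge-2C\lambda^{\delta-1}\dot\lambda.
\]
Integrating, we get $\sigma\ge1-C\lambda^\delta$. Hence $|p|^2\ge2\Phi(1-C\lambda^\delta)$, and \eqref{red} gives $-V\ge\Phi(1-C\lambda^\delta)$. For small $\ve$, property (b) shows that $x$ does not reach the relative boundary of $\Sigma$.

Next, since $\dot\lambda\ge\frac12\sqrt\Phi$,
\[
\int_0^t\Phi^{3/2}\,ds\le2\int_{\lambda_0}^{\lambda}\Phi\,d\lambda\le2\ve\Phi(\lambda).
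\]
So \eqref{h1} gives $\|v\|_H^2\le C_1(1+K^{3/2}\ve)\Phi$. We fix $K\ge4C_1$, large enough for \eqref{boot} to hold strictly at $t=0$, and take $\ve\le K^{-3/2}$. Then $\|v\|_H^2\le\frac12K\Phi$. By \eqref{h2}, $d_X(u)\ls\sqrt K\,\ve$, so that $d_X(u)<\ve_1/2$ for small $\ve$.

By Lemma \ref{lwp}, the solution therefore exists and satisfies \eqref{boot} until $\lambda=\ve$. This happens at a finite time $t_1$, because $\dot\lambda\ge\frac12\sqrt{\Phi(\lambda_0)}$. At that time $\ve=|x(\tilde u-u_*)|\ls d_H(u(t_1))$. Since $\lambda_0$ can be arbitrarily small, the theorem is proved.
\end{proof}

\begin{remark}
The proof gives $\dot\lambda=\sqrt{2\kappa}\,\lambda^{k/2}(1+O(\lambda^\delta))$. If $u_*$ is not linearly stable, then $k=2$, and $t_1$ is of order $\log(1/\lambda_0)$. If $u_*$ is linearly stable, then $k>2$, and $t_1$ is of order $\lambda_0^{1-k/2}$.
\end{remark}

\section{Proof of Theorem \ref{kaup}}\label{sec:kaup}

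We use the following two facts, which are proved in Appendices \ref{sec:cpt} and \ref{sec:newt}.

\begin{lemma}\label{cpt}
The masses of all boson stars are bounded. The central values $\phi(0)$ of the linearly stable stars are bounded. For each $M_0>0$, the linearly stable stars with mass at least $M_0$ form a compact subset of $X$.
\end{lemma}

\begin{lemma}\label{newt}
There exists a linearly stable boson star.
\end{lemma}

We also need a way to produce linearly stable stars near a given star.

\begin{lemma}\label{min}
Let $(x,n)$ be close to $(0,N_*)$, and let $x$ be a local minimum point of $V(\cdot,n)$. Then $\Psi(x,n)$ is a linearly stable boson star.
\end{lemma}

\begin{proof}
By \eqref{LS}, $\Psi=\Psi(x,n)$ solves \eqref{SP} with frequency $\varpi$. By \eqref{exp}, it is a local minimizer of $M$ in $X\cap H_+$ at fixed charge. So its Hessian is nonnegative on the tangent space.

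It remains to check positivity. For $u_*$, the form in \eqref{gs} has a simple isolated lowest eigenvalue $0$. For $\Psi$, the coefficients are uniformly close to those for $u_*$, so the second min-max value is still positive. Hence the first component of $\Psi$, which is a null vector, is the ground state of the form. Being close to $\phi$, it is positive.
\end{proof}

\begin{proof}[Proof of Theorem \ref{kaup}]
A star that is not linearly stable is not a local minimizer, and so it is unstable by Theorem \ref{mt}. This and Lemma \ref{cpt} give (iii). By Lemmas \ref{cpt} and \ref{newt}, the maximum $M_*$ exists, and the set $\mathcal K$ of linearly stable stars of mass $M_*$ is compact.

For (ii), it remains to consider a local minimizer $u_*\in\mathcal K$. Then $V(\cdot,N_*)\ge0$ near $0$. Suppose that $0$ is an isolated zero. For $n$ slightly larger than $N_*$, the function $V(\cdot,n)$ then has an interior minimum on a small ball. The minimum value is positive, because $\pt_nV=\varpi>0$. Lemma \ref{min} gives a linearly stable star of mass larger than $M_*$, which is impossible. So $0$ is not an isolated zero. By the curve selection lemma, the zero set contains an arc through $0$. By Lemma \ref{min}, its image under $\Psi(\cdot,N_*)$ is an arc of stars with constant mass and charge.

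To prove (i), suppose that every star in $\mathcal K$ is a local minimizer. Fix the charge $n_0$ of one of them, and let $\mathcal K_0=\{u\in\mathcal K\mid N(u)=n_0\}$. Apply Proposition \ref{ud} (ii) at each point of $\mathcal K_0$. Choose a small closed ball $B$ about $0$ such that $V(\cdot,n_0)\ge0$ on a neighbourhood of $B$. Choose also an open neighbourhood $O$ of the point in $X\cap H_+$, on which \eqref{exp} holds and $x(u)$ is interior to $B$.

Finitely many of these neighbourhoods $O_i$ cover $\mathcal K_0$. Denote the associated objects by $B_i$, $\Psi_i$, $V_i$, $x^{(i)}$. For $n$ slightly larger than $n_0$, let $u_n$ minimize $M$ on the compact set $\bigcup_i\Psi_i(B_i,n)$. Then $M(u_n)>M_*$, and $M(u_n)\to M_*$ as $n\downarrow n_0$.

Along a sequence, $u_n$ converges to a point $\Psi_i(x,n_0)$ with $V_i(x,n_0)=0$. By Lemma \ref{min}, this point belongs to $\mathcal K_0$. Hence $u_n\in O_j$ for some $j$ and some $n$ as close to $n_0$ as we wish. By \eqref{exp}, the point $\Psi_j(x^{(j)}(u_n),n)$ has mass at most $M(u_n)$, so it is also a minimizer. Thus $V_j(\cdot,n)$ has an interior minimum in $B_j$. Lemma \ref{min} again gives a linearly stable star of mass larger than $M_*$, a contradiction.

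Therefore some star in $\mathcal K$ is not a local minimizer. It is unstable by Theorem \ref{mt}.
\end{proof}

\appendix
\section{Proof of Lemma \ref{cpt}}\label{sec:cpt}

Constants in this appendix are absolute unless stated otherwise. For a boson star put $b=\phi(0)$ and
\[
h=\phi'^2+\chi^2,\qquad\rho=\tfrac12(Ah+\phi^2),\qquad P=\tfrac12(Ah-\phi^2),\qquad\alpha=\sqrt A\,Z.
\]
Recall that $A=1-2m/r$. We have $A\chi^2=\omega^2\phi^2/\alpha^2$, and \eqref{Zc}, \eqref{SP} give
\begin{equation}\label{tov}
m'=r^2\rho,\qquad\frac{\alpha'}{\alpha}=\frac{m+r^3P}{r^2A},\qquad P'=-(\rho+P)\frac{\alpha'}{\alpha}-\frac{2A\phi'^2}{r}.
\end{equation}

\paragraph{Step 1. Monotonicity.}
By exponential decay, $\alpha'>0$ for large $r$. On any interval $(r_1,\infty)$ where $\alpha'>0$, the function $P$ decreases to $0$. So $P>0$ there, and $\alpha'(r_1)>0$ if $r_1>0$. Hence $\alpha'>0$, $P>0$ and $P'<0$ on $(0,\infty)$. In particular $\chi(0)>b$.

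The function $r^2c\phi'$ vanishes at $0$ and at $\infty$, and its derivative has the sign of $\alpha-\omega$. Hence $\phi'<0$. It follows that $\rho=P+\phi^2$ and $m/r^3$ decrease, and that $r^3\rho\le3m$.

We now use Buchdahl's argument \cite{Buch}. By \eqref{tov},
\[
\Big(\frac{\sqrt A\,\alpha'}{r}\Big)'=\frac{\alpha}{\sqrt A}\Big(\Big(\frac m{r^3}\Big)'-\frac{2A\phi'^2}{r}\Big)\le0.
\]
For $t<r$ this gives
\[
\alpha'(t)\ge\frac{\alpha(r)m(r)}{r^3\sqrt{A(r)}}\cdot\frac{t}{\sqrt{1-2m(r)t^2/r^3}}.
\]
Integrating over $(0,r)$, we get $1\ge(1-\sqrt A)/(2\sqrt A)$. Consequently,
\begin{equation}\label{bu}
A\ge\tfrac19,\qquad r^2\phi^2\le r^2\rho\le\tfrac43,\qquad r^2h\le24.
\end{equation}

\paragraph{Step 2. The tail.}
Let $R>0$. By \eqref{bu}, $Z(2R)\le2^{24}Z(R)$. We test \eqref{gs} with a function supported in $[R,2R]$, noting that $Z-\omega^2/c=Z(1-\omega^2/\alpha^2)$. This gives $\omega^2/\alpha(2R)^2\le1+C_0/R^2$. By \eqref{tov}, we also have $\alpha(4R)^2/\alpha(2R)^2\ge1+m(R)/(2R)$.

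Fix $R$ by $Rm(R)=2(C_0+1)$. Since $2m(R)<R$, we have $R^2\ge4(C_0+1)$. Therefore
\begin{equation}\label{gap}
1-\omega^2/\alpha^2\ge1/(2R^2)\qquad\text{for }r\ge4R.
\end{equation}
For $I=-r^2c\phi\phi'>0$ and $r\ge4R$, we obtain
\[
-I'\ge r^2Z\Big(\frac{\phi'^2}9+\frac{\phi^2}{2R^2}\Big)\ge\frac I{CR}.
\]
At some point of $[4R,5R]$ we have $|\phi\phi'|\le\phi(4R)^2/(2R)\ls m(R)/R^4$. Hence $I(5R)\ls Z(5R)m(R)/R^2$. Since $\rho\le\phi'^2+\phi^2$ for $r\ge4R$, it follows that
\begin{equation}\label{tail}
M-m(r)\ls R^2I(r)/Z(r)\ls m(R)e^{-r/(CR)}\qquad\text{for }r\ge5R.
\end{equation}
As $m(5R)\le125\,m(R)$, we conclude that $M\ls m(R)\ls1/R\ls1$.

\paragraph{Step 3. The central value.}
The mechanism here is the almost self-similar core, as for the fluid stars in \cite{HLR}. For $U\in C_c^\infty(0,\infty)$, the vector $q=(0,iU'/(r^2\phi))$ belongs to $T$, and $\zeta(u_*,q)'=-\omega U'/(rc)$. Integrating by parts in \eqref{hess}, we find
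\[
\la Lq,q\ra=\int\frac{c}{r^2\phi^2}\Big(U'^2-\frac{2\chi^2(1-r^2\phi^2)}{A}U^2\Big).
\]
Let $\tau=\log r$, and let a dot above a function now denote $\pt_\tau$. Put
\[
y=r^2\chi^2,\qquad z=r\phi',\qquad s=r\phi,\qquad\gamma=\frac{\dot c}{c}=\frac{1-s^2}{A}-1.
\]
These are bounded by \eqref{bu}, and $\pt_\tau(1/A)=(y+z^2-\gamma)/A$. For $U=r^{3/2}c^{-1/2}\phi\,\eta(\tau)$, we get
\begin{equation}\label{test}
\la Lq,q\ra=\int_\R\Big\{\Big(\dot\eta+\Big(\frac{3-\gamma}2+\frac z\phi\Big)\eta\Big)^2-2y(1+\gamma)\eta^2\Big\}\,d\tau.
\end{equation}

By \eqref{SP}, $-r^2c\phi'\le\int_0^rcy/\phi\,dt$. Hence $\phi|z|\le9r^{-1}\int_0^ry\,dt\le216$.

Let $r_0=1/\chi(0)$ and $\tau_0=\log r_0$. Since $\rho\le\rho(0)\le r_0^{-2}$, we have $y\le18(r/r_0)^2$ and $\gamma\le6(r/r_0)^2$. Therefore
\[
\int_{-\infty}^{\tau_0}\gamma\,d\tau\le3,\qquad\phi^2\ge b^2-C(1+\tau-\tau_0)\quad\text{for }\tau\ge\tau_0.
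\]
For large $b$, it follows that $\phi\ge b/2$ up to $\tau_1=\tau_0+b^2/C$. Since $s(\tau_1)\le2$, we obtain $s\le rb\le4e^{\tau-\tau_1}$.

Fix $\ell>2$ and let $J=[\tau_0,\tau_0+\ell]$. As $b\to\infty$, both $s$ and $z$ tend to $0$ uniformly on $J$. Hence
\[
y(1+\gamma)=\pt_\tau(1/A)+\gamma(1+\gamma)+o(1)\qquad\text{on }J.
\]
Moreover,
\[
24\ge y=\Big(\frac{r\phi}{r_0b}\Big)^2\exp\Big(-2\int_{-\infty}^\tau\gamma\,d\tau\Big),
\]
so $\int_J\gamma\,d\tau\ge\ell-C$. Take $\eta$ supported in $J$, with $0\le\eta\le1$, $|\dot\eta|\le2$, and $\eta=1$ on $[\tau_0+1,\tau_0+\ell-1]$. Then \eqref{test} gives
\[
\la Lq,q\ra\le C+\int_J\Big(\frac94-\frac72\gamma-\frac74\gamma^2\Big)\,d\tau+o(1)\le C-\frac54\ell+o(1).
\]
This is negative if $\ell$ is large and $b$ exceeds an absolute constant. So $b$ is bounded for linearly stable stars.

\paragraph{Step 4. Compactness.}
Equation \eqref{SP} can be written as
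\[
y=s^2/A-\pt_\tau(\phi z)+z^2-(1+\gamma)\phi z.
\]
Since $z$ is bounded and $\int_\R|z|\,d\tau=b$, we get
\[
\int_0^1rh\,dr=\int_{-\infty}^0(y+z^2)\,d\tau\ls1+b^2.
\]
Also $\int_1^\infty rh\,dr\le18M$. Hence, for linearly stable stars, $Z(0)$ and $c\ge Z(0)/9$ are bounded below. So is $\omega$, because $\chi(0)>b$ means $\omega>Z(0)$.

It follows that $\rho(0)$ and $c'=Z(2m/r^2-r\phi^2)$ are bounded. These stars are bounded in $H$ by their mass, and therefore bounded in $X$ by \eqref{SP}.

If moreover $M\ge M_0$, then $R\le C(M_0)$ by Step 2. By \eqref{tail} and Rellich's theorem, any sequence of such stars has a subsequence that converges in $H$, with convergent frequencies. By Lemma \ref{calc} (i), the limit solves \eqref{SP}, and by \eqref{ell} the convergence holds in $X$. The limit has mass at least $M_0$ and $\phi\ge0$, so $\phi>0$. Linear stability passes to the limit, because $L$ and $T$ depend continuously on the star. This proves Lemma \ref{cpt}.\qed

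\section{Proof of Lemma \ref{newt}}\label{sec:newt}

We perturb from the Newtonian limit. Let $\phi_0$ be the positive radial ground state of the Choquard equation
\[
-\Delta\phi_0+\phi_0-2W\phi_0=0,\qquad W=(-\Delta)^{-1}\phi_0^2,
\]
and let $L_+f=(-\Delta+1-2W)f-4\phi_0(-\Delta)^{-1}(\phi_0f)$. By Lieb \cite{Lieb}, $\phi_0$ minimizes the energy at fixed $L^2$ norm. Hence $L_+\ge0$ on $\phi_0^\perp$. By Lenzmann \cite{Lenz}, $L_+$ has no radial null vector. Scaling gives $L_+(2\phi_0+r\phi_0')=-2\phi_0$, and $2\phi_0+r\phi_0'$ is not orthogonal to $\phi_0$. Therefore $L_+$ is coercive on the radial functions in $H^1\cap\phi_0^\perp$.

Put $\omega^2=1-\ve^2$ and $u_*=\ve^2(\varphi,i\xi)(\ve r)$, and write $r$ for the scaled variable $\ve r$. Then \eqref{Zc} and \eqref{SP} become
\begin{gather*}
Z=\exp\Big(-\ve^2\int_r^\infty s(\ve^2\varphi'^2+\xi^2)\,ds\Big),\qquad c=\frac1r\int_0^rZ(1-\ve^2s^2\varphi^2)\,ds,\\
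c\xi-\omega\varphi=0,\qquad-r^{-2}(r^2c\varphi')'+\ve^{-2}(Z-\omega^2/c)\varphi=0.
\end{gather*}
By \eqref{b1}, the left-hand sides in the last line are analytic in $(\ve^2,\varphi,\xi)\in\R\times H^2\times H^1$ near $\ve=0$, with values in $H^1\times L^2$. At $\ve=0$ the system reduces to $\xi=\varphi$ and the Choquard equation. Its linearization at $(\phi_0,\phi_0)$ is invertible, because $L_+$ is. The implicit function theorem gives solutions for small $\ve$, and $\ve^{-2}(Z-\omega^2/c)\to1-2W$ uniformly. Since $\phi_0$ is the ground state of $-\Delta+1-2W$, we get $\varphi>0$ as in Lemma \ref{min}.

Write a vector in $H_+$ as $y=\ve^2(f,ig)(\ve r)$ with $g=\omega f/c+\ve\tilde g$. By \eqref{hess}, in the scaled variable,
\begin{align*}
\ve^{-3}\la Ly,y\ra={}&\int r^2\big(cf'^2+c\tilde g^2+\ve^{-2}(Z-\omega^2/c)f^2\big)\\
&-\int Z\big(4r^2\varphi f\zeta_1+2(1-\ve^2r^2\varphi^2)\zeta_1^2\big),
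\end{align*}
where $\zeta_1=\int_r^\infty s(\ve^2\varphi'f'+\xi g)\,ds$. For $\zeta_0=\int_r^\infty s\phi_0f\,ds$, integration by parts gives
\[
\int\zeta_0^2=2\int r^2\phi_0f\zeta_0=\int r^2\phi_0f\,(-\Delta)^{-1}(\phi_0f).
\]
Hence, as $\ve\to0$, the form above converges in norm on $(f,\tilde g)\in H^1\times L^2$ to $\la L_+f,f\ra+\|\tilde g\|_{L^2}^2$. The functional $\int r^2(\xi f+\varphi g)$, which defines $T$, converges in norm to $2\int r^2\phi_0f$. So $L$ is positive on $T$ for small $\ve$.\qed

\end{document}
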